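\documentclass[11pt,letterpaper]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\e}{\varepsilon}
\renewcommand{\d}{{\rm d}}
\newcommand{\dD}{{\rm d}_\Delta}
\newcommand{\h}{\hookrightarrow_{h}}
\newcommand{\PP}{\mathcal P}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ov}{ov}

\begin{document}

\title{Acylindrical hyperbolicity of biautomatic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a biautomatic group is virtually cyclic, acylindrically hyperbolic, or of linear divergence. The same holds for every group acting geometrically on a space with an invariant consistent bicombing, a class that also contains CAT(0), Busemann, and hierarchically hyperbolic groups. For these groups we show that the hyperbolically embedded subgroups are exactly the almost malnormal Morse subgroups, and that any finite set of Morse elements is loxodromic for a single acylindrical action. Within this class, our results answer a question of Osin and the quasi-isometry question of Dahmani, Guirardel, and Osin.
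\end{abstract}

\vspace{-2mm} \hspace{3mm} \textbf{MSC Subject Classification:} 20F67, 20F65.

\tableofcontents

\section{Introduction}

Following Osin \cite{Osi}, a group is called \emph{acylindrically hyperbolic} if it has a non-elementary acylindrical action on a hyperbolic space. The definition involves an auxiliary space, but for a finitely generated group the property leaves traces in the Cayley graph. Recall that a subset is \emph{Morse} if quasi-geodesics with endpoints in it stay close to it. By the work of Sisto \cite{Sis2} and Dru\c tu--Mozes--Sapir \cite{DMS}, we have
\begin{equation}\label{chain}
\begin{array}{c}\text{acylindrical}\\ \text{hyperbolicity}\end{array}
\Longrightarrow
\begin{array}{c}\text{existence of a}\\ \text{Morse element}\end{array}
\Longrightarrow
\begin{array}{c}\text{cut points in some}\\ \text{asymptotic cone,}\end{array}
\end{equation}
and the last condition means that the divergence of the group is not linear. Neither implication can be reversed in general. Olshanskii, Osin, and Sapir \cite{OOS} constructed groups with Morse elements all of whose proper subgroups are cyclic, and torsion groups with cut points in asymptotic cones.

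It is natural to ask whether non-positive curvature rules out such examples, so that acylindrical hyperbolicity can be read off the word metric. This is known in two settings where a good deal of extra structure is available. For CAT(0) groups one uses rank one geodesics \cite{CS,KR,Sis1}, and a hierarchically hyperbolic group comes with actions on hyperbolic spaces from the outset \cite{ABD,DHS}. A biautomatic group has neither convexity of the metric nor a hierarchy; one is only given a family of paths that fellow travel. For spaces with a bounded combing, Dru\c tu, Spriano, and Zbinden \cite{DSZ} proved a weak local-to-global property of Morse geodesics. Properties of this kind are compared with acylindrical hyperbolicity in \cite{AZ}.

The purpose of this paper is to show that fellow travelling paths are enough, provided their subpaths fellow travel as well. A \emph{consistent bicombing} of a geodesic space is a set of uniform quasi-geodesics which connects all pairs of points, is closed under taking subpaths, and in which paths with close endpoints are close (see Definition \ref{bic}). We call a group \emph{consistently bicombable} if it acts properly and coboundedly on a geodesic space and preserves such a set. Examples include all biautomatic groups, in particular systolic groups, as well as CAT(0) groups, Busemann groups, and hierarchically hyperbolic groups. Our main result reverses both implications in (\ref{chain}).

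\begin{thm}\label{main}
Let $G$ be an infinite consistently bicombable group, for instance an infinite biautomatic group. Then the following conditions are equivalent.
\begin{enumerate}
\item[(a)] $G$ is acylindrically hyperbolic or virtually cyclic.
\item[(b)] $G$ contains a Morse element.
\item[(c)] The Cayley graph of $G$ contains a Morse geodesic ray.
\item[(d)] Every asymptotic cone of $G$ has a cut point.
\item[(e)] Some asymptotic cone of $G$ has a cut point.
\item[(f)] The divergence of $G$ is not linear.
\end{enumerate}
\end{thm}

To our knowledge, neither (b) $\Rightarrow$ (a) nor (e) $\Rightarrow$ (b) was known for biautomatic groups.

The two basic objects of the theory, hyperbolically embedded subgroups \cite{DGO} and generalized loxodromic elements \cite{Osi}, can be described in the same intrinsic terms.

\begin{thm}\label{he}
Let $G$ be a consistently bicombable group. A finite collection of subgroups of $G$ is hyperbolically embedded if and only if it is almost malnormal and consists of Morse subgroups.
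\end{thm}

The ``only if'' part holds in all finitely generated groups \cite{DGO,Sis2}. The converse was proved for hierarchically hyperbolic groups by Russell, Spriano, and Tran \cite{RST}. Closely related results state that Morse subsets are strongly contracting in CAT(0) spaces \cite{Cas} and in injective spaces \cite{SZ}.

An element is \emph{generalized loxodromic} if it is loxodromic for some acylindrical action on a hyperbolic space. Osin asked whether two such elements are always loxodromic for the same acylindrical action \cite[Question 6.12]{Osi}. In our class the answer is positive.

\begin{thm}\label{lox}
Let $G$ be a consistently bicombable group. An element of $G$ is generalized loxodromic if and only if it is Morse. Moreover, for every finite set of Morse elements there is an acylindrical action of $G$ on a hyperbolic Cayley graph for which all of them are loxodromic.
\end{thm}

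We record three consequences. Dahmani, Guirardel, and Osin asked whether acylindrical hyperbolicity is a quasi-isometry invariant \cite[Problem 9.1]{DGO}; see \cite{MO} for the case of finite extensions and \cite{GHPS} for results on groups quasi-isometric to hierarchically hyperbolic ones.

\begin{cor}\label{qi}
If a consistently bicombable group is quasi-isometric to a finitely generated acylindrically hyperbolic group, then it is acylindrically hyperbolic.
\end{cor}

\begin{cor}\label{alt}
A biautomatic group that is not virtually cyclic either has linear divergence or is $SQ$-universal, contains a non-abelian free subgroup, and has infinite dimensional second bounded cohomology.
\end{cor}

\begin{cor}\label{int}
In a consistently bicombable group, the intersection of two hyperbolically embedded subgroups is hyperbolically embedded.
\end{cor}

We do not settle the questions from \cite{DGO,MO,Osi} for arbitrary groups. The proofs use both invariance and consistency of the bicombing, so they do not cover all automatic or all semihyperbolic groups either.

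All three theorems come from one local-to-global statement. We introduce \emph{narrow} subsets, defined by a condition on paths of bounded length, and show that they have projections which control \emph{all} paths of the bicombing. In the language of Sisto \cite{Sis1}, they are contracting for this path system. The bound on the length depends only on the constant of the bicombing, and this constant does not grow when the space is scaled down. It therefore suffices to find one sufficiently long narrow geodesic at one scale, and a single cut point in a single asymptotic cone provides it.

Section 2 contains definitions, examples, and the results we quote. Narrow subsets are studied in Section 3. In Section 4 we construct a hyperbolic graph and prove Theorem \ref{main}. Theorems \ref{he} and \ref{lox} are proved in Sections 5 and 6, and the corollaries in Section 7.

\section{Preliminaries}

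\paragraph{2.1. Notation and conventions.}
Metric spaces are geodesic and actions are isometric. An action on $S$ is \emph{proper} if the set $\{g\mid \d(x,gx)\le r\}$ is finite for all $x\in S$ and $r>0$. Paths are rectifiable and parametrized by arc length, and constant paths are allowed. We write $p_-$, $p_+$, and $\ell(p)$ for the origin, terminus, and length of a path $p$. A point of $p$ is always considered together with its parameter. For $s\ge1$, we denote by $S/s$ the space $S$ with the metric $\d/s$.

\paragraph{2.2. Bicombings.}

\begin{defn}\label{bic}
A set $\PP$ of paths in $S$ is a \emph{consistent bicombing} with constant $\kappa\ge1$ if the following hold.
\begin{enumerate}
\item[(B$_1$)] For all $x,y\in S$, some path in $\PP$ goes from $x$ to $y$.
\item[(B$_2$)] Every subpath of a path in $\PP$ belongs to $\PP$.
\item[(B$_3$)] $\ell(p)\le\kappa(\d(p_-,p_+)+1)$ for all $p\in\PP$.
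\item[(B$_4$)] The Hausdorff distance between any $p,q\in\PP$ is at most $\kappa(\d(p_-,q_-)+\d(p_+,q_+)+1)$.
\end{enumerate}
A group is \emph{consistently bicombable} if it acts properly and coboundedly on a space with an invariant consistent bicombing.
\end{defn}

Such a group is finitely generated, and its orbit maps are quasi-isometries. We do not require $\PP$ to be closed under reversing paths, but the set of reversed paths satisfies the same axioms. We will use repeatedly that \emph{$\PP$ is a consistent bicombing of $S/s$ with the same constant $\kappa$ for every $s\ge1$}.

The geodesics of a CAT(0) or Busemann space form a consistent bicombing. The next two lemmas give the other examples mentioned in the introduction.

\begin{lem}\label{biaut}
Biautomatic groups are consistently bicombable.
\end{lem}

\begin{proof}
A biautomatic group has a regular language $\mathcal L$ of unique representatives whose words label uniform quasi-geodesics in the Cayley graph $\Gamma$ and have the two-sided fellow traveller property \cite[Sections 2.5 and 3.3]{Eps}. Thus the paths labelled by words of $\mathcal L$ satisfy (B$_3$) and (B$_4$). Let $\PP_0$ be the set of edge paths labelled by subwords of words of $\mathcal L$, and let $n$ be the number of states of an automaton accepting $\mathcal L$. For every such subword $U$ there are words $V,W$ of length at most $n$ with $VUW\in\mathcal L$. Hence $\PP_0$ satisfies (B$_3$) and (B$_4$) with a larger constant. Let $\PP$ consist of all subpaths of paths $epe'$, where $p\in\PP_0$ and $e,e'$ are edges of $\Gamma$. This set is invariant and satisfies (B$_1$) and (B$_2$). Each of its paths differs from a path of $\PP_0$ by end pieces of length at most $1$, so (B$_3$) and (B$_4$) persist.
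\end{proof}

In particular, the lemma applies to systolic groups \cite{JS}. A \emph{conical bicombing} assigns to all $x,y\in S$ a constant speed geodesic $\sigma_{xy}\colon[0,1]\to S$ from $x$ to $y$ so that
$$\d(\sigma_{xy}(t),\sigma_{x'y'}(t))\le(1-t)\d(x,x')+t\d(y,y').$$
The chains of midpoints used below are borrowed from Descombes--Lang \cite{DL} and Basso \cite{Bas}.

\begin{lem}\label{con}
A complete space with an invariant conical bicombing has an invariant consistent bicombing.
\end{lem}

\begin{proof}
Let $m(x,y)=\sigma_{xy}(1/2)$. Call $x_0,\dots,x_n$, where $n\ge 1$, a \emph{chain} if $x_i=m(x_{i-1},x_{i+1})$ for $0<i<n$. For two chains with $n$ steps the sequence $\d(x_i,y_i)$ is convex, so
\begin{equation}\label{cvx}
\d(x_i,y_i)\le\max\{\d(x_0,y_0),\d(x_n,y_n)\}.
\end{equation}
Fix $n$, $x_0$, and $x_n$. The map replacing every inner term $x_i$ of a sequence by $m(x_{i-1},x_{i+1})$ is a strict contraction for the metric $\max_{0<i<n}\d(x_i,y_i)/(i(n-i))$. It preserves the non-empty closed set of sequences whose steps are at most $\d(x_0,x_n)/n$. Hence there is a unique chain with $n$ steps from $x_0$ to $x_n$, its steps have equal length, and the concatenation of the paths $\sigma_{x_{i-1}x_i}$ is a geodesic.

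Call a chain \emph{tight} if $n-1\le\d(x_0,x_n)\le n$. Any two points are joined by a tight chain, and subchains of tight chains are tight. Let $x_0,\dots,x_n$ and $y_0,\dots,y_{n'}$ be tight, with $n\le n'$, and put $r=\d(x_0,y_0)+\d(x_n,y_{n'})$. Then $n'-n\le r+1$, and (\ref{cvx}) gives $\d(x_i,y_i)\le2r+1$ for $i\le n$. So the subpaths of the geodesics associated to tight chains form a consistent bicombing.
\end{proof}

Injective metric spaces are complete and have conical bicombings invariant under all isometries \cite[Proposition 3.8]{Lang}. Hierarchically hyperbolic groups act on injective spaces properly and coboundedly \cite{HHP}, so they are consistently bicombable.

\paragraph{2.3. Morse subsets and asymptotic cones.}
A path $q$ is a \emph{$k$-quasi-geodesic} if $\ell(q')\le k\d(q'_-,q'_+)+1$ for all subpaths $q'$ of $q$. A subset $A$ is \emph{Morse with gauge $\nu$} if, for all $k\ge1$, every $k$-quasi-geodesic with endpoints in $A$ lies in the $\nu(k)$-neighborhood of $A$. Being Morse is preserved by quasi-isometries and by passing to a set at finite Hausdorff distance. We also use the standard fact that the geodesic segments with endpoints on a given Morse quasi-geodesic have a common gauge. A subgroup of a finitely generated group is Morse if it is a Morse subset of the Cayley graph. An element $g$ is Morse if $n\mapsto g^n$ is a quasi-isometric embedding with Morse image.

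For the definitions of asymptotic cones and divergence we refer to \cite{DMS}.

\begin{lem}[{\cite[Propositions 1.1 and 3.24]{DMS}}]\label{DMS}
An infinite finitely generated group has linear divergence if and only if none of its asymptotic cones has a cut point. If it contains a Morse element, then all of its asymptotic cones have cut points.
\end{lem}

\paragraph{2.4. Actions on hyperbolic spaces.}
We verify hyperbolicity by the following criterion.

\begin{lem}[{\cite[Proposition 3.1]{Bow}}]\label{guess}
For every $c$ there exists $\delta$ with the following property. Let $\Delta$ be a connected graph. Suppose that for all vertices $x,y$ we are given a connected subgraph $L(x,y)$ containing them, such that $L(x,y)$ lies in the $c$-neighborhood of $L(x,z)\cup L(z,y)$ for all $x,y,z$, and $L(x,y)$ has diameter at most $c$ in $\Delta$ whenever $\dD(x,y)\le1$. Then $\Delta$ is $\delta$-hyperbolic, and $L(x,y)$ is at Hausdorff distance at most $\delta$ from every geodesic between $x$ and $y$.
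\end{lem}

The first part of the next lemma is \cite[Corollary 6.7]{Osi}. For the second, see \cite[Propositions 3.1 and 3.2]{CCMT}.

\begin{lem}\label{act}
Let $G$ act on a $\delta$-hyperbolic space. If the orbits are bounded, then some orbit has diameter at most $4\delta+1$. If they are unbounded and the action is cobounded, then $G$ contains a loxodromic element.
\end{lem}

A loxodromic element $g\in G$ is \emph{WPD} if for every point $x$ and every $\e>0$ there is $n$ such that only finitely many elements of $G$ move both $x$ and $g^nx$ by at most $\e$.

\begin{lem}[{\cite[Theorems 1.2 and 1.4]{Osi}, \cite{Sis2}}]\label{wpd}
Let $G$ be a group.
\begin{enumerate}
\item[(a)] If $G$ acts on a hyperbolic space with a loxodromic WPD element, then $G$ is acylindrically hyperbolic or virtually cyclic.
\item[(b)] If $G$ is finitely generated, then its generalized loxodromic elements are Morse. In particular, a finitely generated acylindrically hyperbolic group contains a Morse element.
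\end{enumerate}
\end{lem}

\paragraph{2.5. Hyperbolically embedded subgroups.}
Let $H_1,\dots,H_k\le G$, let $\mathcal H=H_1\sqcup\dots\sqcup H_k$, and let $X\subseteq G$ generate $G$ together with these subgroups. A path in the Cayley graph $\Gamma(G,X\sqcup\mathcal H)$ is \emph{$i$-admissible} if it contains no edge that is labelled by a letter of $H_i$ and joins two elements of $H_i$. One writes $\{H_1,\dots,H_k\}\h(G,X)$ if this graph is hyperbolic and, for all $i$ and $n$, only finitely many elements of $H_i$ are joined to $1$ by $i$-admissible paths of length at most $n$. The collection is \emph{hyperbolically embedded} if this holds for some $X$ \cite{DGO}. It is \emph{almost malnormal} if $gH_ig^{-1}\cap H_j$ is finite unless $i=j$ and $g\in H_i$.

\begin{lem}[{\cite[Proposition 4.33]{DGO}, \cite{Sis2}}]\label{nec}
A finite hyperbolically embedded collection of subgroups of a finitely generated group is almost malnormal and consists of Morse subgroups.
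\end{lem}

\section{Projections to narrow subsets}

For a non-empty subset $A$ of a space $S$, put $A^+=\{x\in S\mid\d(x,A)\le1\}$. We say that a path \emph{avoids} $A$ if each of its points is at distance at least $1$ from $A$.

\begin{defn}
A non-empty connected subset $A\subseteq S$ is \emph{$N$-narrow} if $\d(q_-,q_+)\le10$ for every path $q$ of length at most $N$ that avoids $A$ and has both endpoints in $A^+$.
\end{defn}

We first describe two sources of narrow subsets. Neither requires a bicombing. The first lemma is a form of the familiar relation between the Morse property and divergence (cf.\ \cite[Proposition 3.24]{DMS}).

\begin{lem}\label{morse}
For every gauge $\nu$ and every $N>0$, there exists $s_0$ such that every non-empty connected Morse subset $A\subseteq S$ with gauge $\nu$ is $N$-narrow in $S/s$ for all $s\ge s_0$.
\end{lem}

\begin{proof}
Let $k=N+4$ and $s\ge s_0=2\nu(k+1)+1$. Distances are measured in $S$. Suppose that a path $q$ of length at most $Ns$ stays at distance at least $s$ from $A$, that $\d(q_\pm,A)=s$, and that $\d(q_-,q_+)>10s$. Extend $q$ by geodesics of length at most $3s/2$ to a path $q_0$ between points $a,b\in A$. Then $\d(a,b)>7s$. The set
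$$C=\{c\in A\mid3s\le\d(a,c)\le4s\}$$
is non-empty because $A$ is connected, and $\d(q_0,C)\ge s$.

For a path $p$ from $a$ to $b$, let
$$\Phi(p)=\ell(p)+2k\max\{0,\,s-\d(p,C)\}.$$
Choose $p$ with $\Phi(p)\le\inf\Phi+1$. Then $\Phi(p)\le\Phi(q_0)+1\le ks$, so $\d(p,C)\ge s/2$. Replacing a subpath $p'$ of $p$ by a geodesic of length $t=\d(p'_-,p'_+)$ decreases the distance to $C$ by at most $t/2$. Hence $\ell(p')-t\le kt+1$. So $p$ is a $(k+1)$-quasi-geodesic, and each of its points is at distance less than $s/2$ from $A$. Take a point $w$ of $p$ with $\d(a,w)=7s/2$. A point of $A$ at distance less than $s/2$ from $w$ belongs to $C$, a contradiction.
\end{proof}

\begin{lem}\label{cut}
Suppose that a group acts coboundedly on $S$ and that some asymptotic cone of $S$ has a cut point. Then for all $N,L>0$ there are arbitrarily large $s$ such that $S/s$ contains an $N$-narrow geodesic segment of length at least $L$.
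\end{lem}

\begin{proof}
Let $\mathcal C=\lim_\omega S/d_n$ be such a cone. It is geodesic and homogeneous. Hence there is $\e>0$ such that, for every $c\in\mathcal C$, at least two components of $\mathcal C\setminus\{c\}$ contain points at distance $\e$ from $c$. Fix an integer $m>L$. Choose $c_0,\dots,c_m$ inductively so that $\d(c_i,c_{i+1})=\e$ and $c_i$ separates $c_{i-1}$ from $c_{i+1}$.

The concatenation $[c_0,c_1]\cdots[c_{m-1},c_m]$ is a geodesic. Indeed, if its part from $c_0$ to $c_i$ is a geodesic, then $c_0$ and $c_{i-1}$ lie in the same component of $\mathcal C\setminus\{c_i\}$, so every path from $c_0$ to $c_{i+1}$ passes through $c_i$. It also follows that $c_i$ separates $c_0$ from $c_m$ for $0<i<m$.

Let $\gamma_n$ be geodesics in $S$ joining representatives of $c_0$ and $c_m$. Their limit $\gamma$ is a geodesic from $c_0$ to $c_m$. It passes through each $c_i$, and the two parts of $\gamma\setminus\{c_i\}$ lie in different components of $\mathcal C\setminus\{c_i\}$. Put $s_n=\e d_n$. The length of $\gamma_n$ in $S/s_n$ tends to $m$ along $\omega$.

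Suppose that $\gamma_n$ is not $N$-narrow in $S/s_n$ for $\omega$-almost all $n$. The paths witnessing this have bounded length after rescaling, so they converge to a path $q$ in $\mathcal C$ with
$$\d(q,\gamma)\ge\e,\qquad\d(q_\pm,\gamma)=\e,\qquad\d(q_-,q_+)\ge10\e.$$
Extend $q$ by geodesics of length $\e$ to a path between points $a,b\in\gamma$. Since $\d(a,b)\ge8\e$, some $c_i$ lies on $\gamma$ between $a$ and $b$, at distance more than $\e$ from both. The extended path misses $c_i$, a contradiction.
\end{proof}

In the rest of this section $\PP$ is a consistent bicombing of $S$ with constant $\kappa$. If $p\in\PP$ meets $A^+$, we call its first and last points in $A^+$ its \emph{entry} and \emph{exit points}. For $x\in S$, let $E(x)$ be the set of entry points of paths of $\PP$ starting at $x$, and let $E'(x)$ be the set of exit points of paths of $\PP$ ending at $x$. Both sets are non-empty by (B$_1$), and both equal $\{x\}$ if $x\in A^+$. Define
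$$\Pi_A(x)=E(x)\cup E'(x),\qquad\d_A(x,y)=\diam(\Pi_A(x)\cup\Pi_A(y)).$$
The function $\d_A$ is symmetric, satisfies the triangle inequality, and agrees with $\d$ on $A^+$. The following local-to-global statement is the key step of the paper.

\begin{prop}\label{ltg}
There are constants $N,M,D$, depending only on $\kappa$, such that the following hold for every $N$-narrow subset $A\subseteq S$.
\begin{enumerate}
\item[(a)] Every path of $\PP$ with endpoints in $A^+$ lies in the $M$-neighborhood of $A$.
\item[(b)] $\diam\Pi_A(x)\le D$ for all $x\in S$.
\item[(c)] If $p\in\PP$ does not meet $A^+$, then $\d_A(p_-,p_+)\le D$.
\end{enumerate}
\end{prop}

To make it clear that the choice of constants is not circular, we list them now. Let $\lambda(r)=\kappa(2r+12)$, and put
\begin{gather*}
M=11\kappa+1,\qquad r_0=3\kappa^2+1,\qquad\mu=\lambda(M+\kappa(2r_0+1)),\qquad R=r_0+\mu,\\
r_1=\kappa(R+11),\qquad\lambda_1=\lambda(r_1+1),\qquad N=4\kappa\lambda_1,\qquad D=3(\mu+4\kappa+20).
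\end{gather*}
Fix an $N$-narrow subset $A$. Since $A$ is connected and $S$ is geodesic, any two points of $A^+$ are joined by a finite sequence in $A^+$ with steps of length at most $1$. The proof moves an endpoint of a path by one such step at a time. Each step creates a bounded error by (B$_4$), and narrowness removes this error before the next step is made.

\begin{lem}\label{escape}
Let $1\le r\le r_1+1$. If $p\in\PP$ avoids $A$ and $\ell(p)=\lambda(r)$, then at least one endpoint of $p$ is at distance more than $r$ from $A$.
\end{lem}

\begin{proof}
Otherwise each endpoint is joined to $A^+$ by a path of length at most $r$ that avoids $A$: take a geodesic of length at most $r+1$ to a point of $A$ and stop when it reaches $A^+$. Since $\lambda(r)+2r\le N$, narrowness gives $\d(p_-,p_+)\le2r+10$. Then $\ell(p)<\lambda(r)$ by (B$_3$), a contradiction.
\end{proof}

\begin{lem}\label{near}
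Part (a) of Proposition \ref{ltg} holds. Moreover, if $p\in\PP$ avoids $A$ and $\d(p_\pm,A)\le r_0$, then $\ell(p)<\mu$.
\end{lem}

\begin{proof}
Let $p\in\PP$ have endpoints in $A^+$. Choose points $p_-=a_0,\dots,a_k=p_+$ of $A^+$ with steps of length at most $1$, and paths $p_i\in\PP$ from $a_0$ to $a_i$, such that $p_0$ is constant and $p_k=p$. Suppose that $p_i$ lies in the $M$-neighborhood of $A$. Then $p_{i+1}$ lies in the $(M+2\kappa)$-neighborhood. A point $x\notin A^+$ of $p_{i+1}$ belongs to a subpath $q$ that avoids $A$ and has endpoints in $A^+$. By Lemma \ref{escape}, applied to subpaths of $q$, we have $\ell(q)<\lambda(M+2\kappa)\le N$. Narrowness now gives $\d(q_-,q_+)\le10$. So $\ell(q)\le11\kappa$ and $\d(x,A)\le M$. Part (a) follows by induction.

If $\d(p_\pm,A)\le r_0$, then (a) and (B$_4$) show that $p$ lies in the $(M+\kappa(2r_0+1))$-neighborhood of $A$. The second claim follows from Lemma \ref{escape}.
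\end{proof}

\begin{lem}\label{entry}
For every $x\in S$, the sets $E(x)$ and $E'(x)$ have diameter at most $10$.
\end{lem}

\begin{proof}
Reversing all paths of $\PP$ interchanges the two sets, so it suffices to consider $E(x)$. We may assume that $x\notin A^+$. Let $p,q\in\PP$ go from $x$ to points of $A^+$, and let $e,f$ be their entry points. The initial subpaths $p_1,q_1$ ending at $e,f$ avoid $A$. We prove two implications:
\begin{align}
\d(p_+,q_+)\le1\;&\Longrightarrow\;\d(e,f)\le R,\label{lip}\\
\d(e,f)\le R+10\;&\Longrightarrow\;\d(e,f)\le10.\label{gap}
\end{align}

Suppose that $\d(p_+,q_+)\le1$. By (B$_4$) there is a point $w$ of $q$ with $\d(w,e)\le2\kappa$. If $w$ lies on $q_1$, then Lemma \ref{near} applies to the subpath from $w$ to $f$ and gives $\d(e,f)\le2\kappa+\mu$. Otherwise $f$ lies on the subpath of $q$ from $x$ to $w$. Comparing this subpath with $p_1$, we find a point $v$ of $p_1$ with $\d(v,f)\le\kappa(2\kappa+1)\le3\kappa^2$. Lemma \ref{near} applies to the subpath from $v$ to $e$ and gives $\d(e,f)\le3\kappa^2+\mu$. This proves (\ref{lip}).

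Now suppose that $\d(e,f)\le R+10$. Then $p_1$ and $q_1$ are at Hausdorff distance at most $r_1$. If $\ell(p_1)\le\lambda_1$, let $v=w=x$. Otherwise let $v$ be the origin of the terminal subpath of $p_1$ of length $\lambda_1$, and let $w$ be a point of $q_1$ with $\d(v,w)\le r_1$. In the latter case $\d(v,A)>r_1+1$ by Lemma \ref{escape}. So in both cases a geodesic $[v,w]$ avoids $A$. Consider the path that goes from $e$ back along $p_1$ to $v$, then along $[v,w]$, and then along $q_1$ to $f$. It avoids $A$, and by (B$_3$) its length is at most
$$\lambda_1+r_1+\kappa(r_1+\lambda_1+R+11)\le4\kappa\lambda_1=N.$$
Narrowness gives (\ref{gap}).

Finally, let $e,f\in E(x)$ be arbitrary. By (B$_2$) they are the entry points of paths of $\PP$ going from $x$ to $e$ and to $f$. Join $e$ to $f$ by a sequence in $A^+$ with steps of length at most $1$, and join $x$ to its inner terms by paths of $\PP$. By (\ref{lip}) we obtain points $e=e_0,\dots,e_k=f$ of $E(x)$ with $\d(e_i,e_{i+1})\le R$. By (\ref{gap}) and induction, $\d(e_0,e_i)\le10$ for all $i$.
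\end{proof}

\begin{lem}\label{splice}
Let $e\in E(x)$ and $e'\in E'(y)$ satisfy $\d(e,e')\ge D/3$. Then every path $p\in\PP$ from $x$ to $y$ meets $A^+$.
\end{lem}

\begin{proof}
By (B$_2$) there is a path $q\in\PP$ from $e'$ to $y$ that meets $A^+$ only at its origin. Choose points $e'=z_0,\dots,z_k=y$ of $q$, where $k\ge1$, with steps of length at most $1$. Then $e'\in E'(z_i)$ for all $i$. Let $p_i\in\PP$ go from $x$ to $z_i$, with $p_k=p$.

The path $p_0$ meets $A^+$. Suppose that $p_i$ does. By Lemma \ref{entry}, its entry and exit points are within distance $10$ of $e$ and $e'$, respectively. By (B$_4$), $p_{i+1}$ contains a point within distance $2\kappa$ of each of them. These two points of $p_{i+1}$ are within distance $2\kappa+1\le r_0$ of $A$, and the distance between them is at least $D/3-20-4\kappa=\mu$. By Lemma \ref{near}, the subpath between them does not avoid $A$. So $p_{i+1}$ meets $A^+$, and the claim follows by induction.
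\end{proof}

\begin{proof}[Proof of Proposition \ref{ltg}]
Part (a) is contained in Lemma \ref{near}. If $x\notin A^+$, the constant path at $x$ does not meet $A^+$. Hence $\diam\Pi_A(x)\le D/3$ by Lemmas \ref{entry} and \ref{splice}, and this is trivially true for $x\in A^+$. This proves (b). If $p$ does not meet $A^+$, then $\Pi_A(p_-)$ and $\Pi_A(p_+)$ are at distance less than $D/3$ by Lemma \ref{splice}, which gives (c).
\end{proof}

Define the \emph{overlap} of $p\in\PP$ with $A$ by $\ov_A(p)=\diam(p\cap A^+)$, with $\diam\emptyset=0$. Proposition \ref{ltg}, together with (B$_3$) for the subpath between the entry and exit points, gives
\begin{equation}\label{ov}
\d_A(p_-,p_+)\le\ov_A(p)+2D,\qquad\ov_A(p)\le\kappa(\d_A(p_-,p_+)+1).
\end{equation}

\section{Proof of Theorem \ref{main}}

We keep the notation of Section 3 and put
$$B=\kappa(4M+1),\qquad K=4M+2B+8\kappa D.$$
Let $\A$ be a family of $N$-narrow subsets of $S$. A path $p\in\PP$ is \emph{transverse} if $\ov_A(p)\le K$ for all $A\in\A$. Subpaths of transverse paths are transverse. Let $\Delta=\Delta(\A)$ be the graph with vertex set $S$ in which two distinct points are adjacent if they are the endpoints of a transverse path, in either order. Collapsing the non-contracting directions in order to obtain a hyperbolic space is an idea used in different forms in \cite{PSZ,Zb}.

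By (B$_3$), points at distance at most $1$ in $S$ are equal or adjacent. Together with (\ref{ov}) this gives
\begin{equation}\label{dist}
\frac{\d_A(x,y)}{K+2D}\le\dD(x,y)\le\lceil\d(x,y)\rceil
\end{equation}
for all $x\ne y$ and all $A\in\A$. In particular, $\Delta$ is connected. We denote by $L(x,y)$ the subgraph spanned by the points of all paths of $\PP$ from $x$ to $y$ or from $y$ to $x$. It is connected as well.

\begin{lem}\label{net}
Let $p\in\PP$, and let $Z$ be a set of points of $p$ that contains $p_-$ and meets every non-transverse subpath of $p$. Then every point of $p$ is within $\dD$-distance $2$ of $Z$.
\end{lem}

\begin{proof}
Consider a point $p(t)$, and let $t_0$ be the supremum of the parameters of points of $Z$ in $[0,t]$. Choose $t_1\in[t_0-1/2,t_0]$ with $p(t_1)\in Z$, and let $t_2=\min\{t,t_0+1/2\}$. Then $\dD(p(t_1),p(t_2))\le1$. The subpath from $p(t_2)$ to $p(t)$ is constant or misses $Z$, so it is transverse.
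\end{proof}

By a \emph{detour} for $p\in\PP$ we mean a sequence $q_1,\dots,q_m\in\PP$, where $1\le m\le3$, for which there are points $p_-=x_0,\dots,x_m=p_+$ such that $q_i$ joins $x_{i-1}$ and $x_i$, in either direction.

\begin{lem}\label{detour}
Suppose that $\A$ consists of geodesic segments. If $q_1,\dots,q_m$ is a detour for $p\in\PP$, then every non-transverse subpath of $p$ contains a point at distance at most $4M$ in $S$ from some $q_i$.
\end{lem}

\begin{proof}
Let $p'$ be a subpath of $p$ with $\ov_A(p')>K$, where $A\in\A$. Let $h(w)$ be the distance from $w$ to the origin of the segment $A$. For $w,w'$ in the $M$-neighborhood of $A$, we have
\begin{equation}\label{height}
\d(w,w')\le|h(w)-h(w')|+4M.
\end{equation}
Let $e_0$ and $e_m$ be the entry and exit points of $p$, and let $\widehat p$ be the subpath between them. It lies in the $M$-neighborhood of $A$. By (\ref{height}), the values of $h$ on the common subpath of $p'$ and $\widehat p$ fill an interval $J$ of length more than $K-4M$.

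Let $I$ be the interval with endpoints $h(e_0)$ and $h(e_m)$. Then $h(\widehat p)$ lies in the $B$-neighborhood of $I$. Indeed, otherwise $\widehat p$ has a subpath of length more than $2B$ at whose endpoints $h$ takes the same value, contrary to (\ref{height}) and (B$_3$). Hence $I\cap J$ has length more than $8D$.

Choose $e_i\in\Pi_A(x_i)$ for $0<i<m$. Since $m\le3$, there is $t\in I\cap J$ with $|t-h(e_i)|>D$ for $i=0,\dots,m$. For some $i$ the number $t$ lies between $h(e_{i-1})$ and $h(e_i)$. Then $\d_A(x_{i-1},x_i)>2D$, so $q_i$ meets $A^+$ by Proposition \ref{ltg} (c). Its entry and exit points are within distance $D$ of $e_{i-1}$ and $e_i$, in some order. Therefore $h$ takes the value $t$ on the subpath of $q_i$ between these points, which lies in the $M$-neighborhood of $A$. Since $t\in J$, the claim follows from (\ref{height}).
\end{proof}

\begin{prop}\label{graph}
There is $\delta$, depending only on $\kappa$, with the following property. Let $G$ act properly on $S$ and preserve $\PP$, and let $\A$ be the family of all $N$-narrow geodesic segments of $S$. Then $\Delta(\A)$ is $\delta$-hyperbolic, $G$ acts on it, and every loxodromic element for this action is WPD.
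\end{prop}

\begin{proof}
The family $\A$ is invariant, so $G$ acts on $\Delta$. By Lemmas \ref{net} and \ref{detour} and (\ref{dist}), every $p\in\PP$ lies within $\dD$-distance $4M+3$ of any detour. Detours with $m=2$ give the first hypothesis of Lemma \ref{guess}. If $\dD(x,y)\le1$, then $x$ and $y$ are joined by a transverse path. It has diameter at most $1$ in $\Delta$ and is a detour for every path of $\PP$ between $x$ and $y$. This gives the second hypothesis. Let $\delta$ be the constant from Lemma \ref{guess}.

Fix $\e>0$ and let $\e'=\e+\delta+4M+3$. It suffices to prove that if $x,y\in S$ and $\dD(x,y)>2\e'+1$, then only finitely many $f\in G$ satisfy $\dD(x,fx)\le\e$ and $\dD(y,fy)\le\e$. Fix $p\in\PP$ from $x$ to $y$. Given such an $f$, choose a detour $q_1,fp,q_3$ for $p$, where $q_1$ goes from $x$ to $fx$ and $q_3$ goes from $fy$ to $y$. By Lemma \ref{guess}, the paths $q_1$ and $q_3$ lie within $\dD$-distance $\e+\delta$ of $x$ and $y$, respectively.

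Suppose that $\d(p,fp)>4M$. By Lemmas \ref{detour} and \ref{net}, every point of $p$ is then within $\dD$-distance $\e'$ of $x$ or of $y$. As the points of $p$ span a connected subgraph of $\Delta$, we obtain $\dD(x,y)\le2\e'+1$, a contradiction. Thus $\d(p,fp)\le4M$, and so $\d(x,fx)\le2\ell(p)+4M$. By properness there are finitely many such $f$.
\end{proof}

We can now certify acylindrical hyperbolicity by a single bounded configuration.

\begin{prop}\label{crit}
There is $L$, depending only on $\kappa$, with the following property. Let $G$ act properly on $S$ and preserve $\PP$, and suppose that every point of $S$ is within distance $1$ of an orbit $Go$. If $S$ contains an $N$-narrow geodesic segment of length at least $L$, then $G$ is acylindrically hyperbolic or virtually cyclic.
\end{prop}

\begin{proof}
Let $\Delta$ and $\delta$ be as in Proposition \ref{graph}, and let $L=(K+2D)(4\delta+8)$. Applying (\ref{dist}) to the given segment and its endpoints, we see that $\diam\Delta\ge4\delta+8$. Every point of the graph $\Delta$ is within distance $3/2$ of $Go$, and hence within distance $3$ of any orbit. If the orbits in $\Delta$ were bounded, Lemma \ref{act} would give $\diam\Delta\le4\delta+7$. So they are unbounded, and by the same lemma $G$ contains a loxodromic element. This element is WPD, and Lemma \ref{wpd} (a) applies.
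\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The implication (a) $\Rightarrow$ (b) is clear for virtually cyclic groups and is Lemma \ref{wpd} (b) otherwise. If $g$ is a Morse element, a limit of geodesics $[1,g^n]$ is a Morse ray, so (b) $\Rightarrow$ (c). The implications (b) $\Rightarrow$ (d) $\Rightarrow$ (e) $\Leftrightarrow$ (f) follow from Lemma \ref{DMS}. It remains to derive (a) from each of (c) and (e).

Let $G$ act properly and coboundedly on $S$ and preserve a consistent bicombing with constant $\kappa$. Let $N$ and $L$ be the constants from Propositions \ref{ltg} and \ref{crit}. We claim that $S/s$ contains an $N$-narrow geodesic segment of length at least $L$ for arbitrarily large $s$. If (c) holds, then $S$ contains arbitrarily long geodesic segments with a common Morse gauge, and we use Lemma \ref{morse}. If (e) holds, we use Lemma \ref{cut}, since the asymptotic cones of $G$ and $S$ are bi-Lipschitz equivalent.

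For large $s$, every point of $S/s$ is within distance $1$ of a given orbit. The bicombing of $S/s$ still has constant $\kappa$, so Proposition \ref{crit} applied to $S/s$ gives (a).
\end{proof}

\section{Hyperbolically embedded subgroups}

We need a standard consequence of almost malnormality.

\begin{lem}\label{maln}
Let $\{H_1,\dots,H_k\}$ be an almost malnormal collection of subgroups of a finitely generated group $G$. For every $r$ there is $r'$ such that the intersection of the $r$-neighborhoods of cosets $aH_i$ and $bH_j$ has diameter at most $r'$, unless $i=j$ and $aH_i=bH_i$.
\end{lem}

\begin{proof}
After a translation we may assume that the intersection contains $1$. This leaves finitely many pairs of cosets, so it suffices to show that each intersection is finite. For every $g$ in it there are $u,v$ of length at most $r$ with $gu\in aH_i$ and $gv\in bH_j$. If $g$ and $g'$ give the same pair $(u,v)$, then $g'g^{-1}$ lies in the finite group $aH_ia^{-1}\cap bH_jb^{-1}$.
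\end{proof}

\begin{proof}[Proof of Theorem \ref{he}]
One direction is Lemma \ref{nec}. Conversely, let $\{H_1,\dots,H_k\}$ be an almost malnormal collection of Morse subgroups. Let $G$ act on $S$ as in Definition \ref{bic}, and fix $o\in S$. The orbits $H_io$ are Morse. In particular, there is $\rho$ such that the closed $\rho$-neighborhood $A_i$ of $H_io$ contains all geodesics with endpoints in $H_io$. The sets $A_i$ are then connected, Morse, and $H_i$-invariant. By Lemma \ref{morse} we can rescale $S$ so that all $A_i$ are $N$-narrow, $\rho\le1$, and every point of $S$ is within distance $1$ of $Go$.

Let $\A=\{gA_i\mid g\in G,\ 1\le i\le k\}$ and $\Delta=\Delta(\A)$. Let $\Delta'$ be obtained from $\Delta$ by adding an edge between any two points that belong to the same member of $\A$.

We first show that $\Delta'$ is hyperbolic. Each $A^+$ with $A\in\A$ has diameter at most $5$ in $\Delta'$. Let $q_1,\dots,q_m$ be a detour for $p\in\PP$ with $m\le2$, and suppose that a subpath $p'$ of $p$ satisfies $\ov_A(p')>K$. Since $K\ge\kappa(2D+1)$, the second inequality in (\ref{ov}) gives $\d_A(p_-,p_+)>2D$. By Proposition \ref{ltg} (c), some $q_i$ meets $A^+$. Thus $p'$ contains a point within distance $5$ of the detour in $\Delta'$. By Lemma \ref{net}, all of $p$ lies within distance $7$ of the detour in $\Delta'$. As in Proposition \ref{graph}, this gives the first hypothesis of Lemma \ref{guess}, and also the second one when $\dD(x,y)\le1$. If $x,y\in A\in\A$, then the vertices of $L(x,y)$ lie in the $M$-neighborhood of $A$ by Proposition \ref{ltg} (a), so $L(x,y)$ has uniformly bounded diameter in $\Delta'$. Hence $\Delta'$ is hyperbolic.

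Let $X=\{g\in G\mid\dD(o,go)\le3\}$. The orbit map sends the endpoints of any edge of $\Gamma(G,X\sqcup\mathcal H)$ to points at distance at most $3$ in $\Delta'$. In the other direction, choose for every $x\in S$ an element $g_x$ with $\d(x,g_xo)\le1$. If $x,y$ are adjacent in $\Delta$, then $g_x^{-1}g_y\in X$. If $x,y\in gA_i$, then both points are within distance $1$ of $gH_io$, so $g_x^{-1}g_y\in XH_iX$. Also $g^{-1}g_{go}\in X$ for all $g\in G$. It follows that $X\cup\mathcal H$ generates $G$ and that $\Gamma(G,X\sqcup\mathcal H)$ is quasi-isometric to $\Delta'$. In particular, it is hyperbolic.

It remains to check the finiteness condition. Fix $i$ and put $A=A_i$. We claim that there is $C$ such that $\d_A(go,g'o)\le C$ whenever $g,g'$ are the endpoints of an edge of an $i$-admissible path. For edges labelled by letters of $X$ this follows from (\ref{dist}) and Proposition \ref{ltg} (b). Suppose that the edge is labelled by a letter of $H_j$. Then $go,g'o\in gA_j$, and either $j\ne i$ or $g\notin H_i$. A path $p\in\PP$ from $go$ to $g'o$ lies in the $M$-neighborhood of $gA_j$. So $p\cap A^+$ is uniformly close to both $gH_jo$ and $H_io$. Since the orbit map $G\to S$ is a quasi-isometry, Lemma \ref{maln} bounds $\ov_A(p)$ uniformly, and the claim follows from (\ref{ov}).

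Now if $h\in H_i$ is joined to $1$ by an $i$-admissible path of length at most $n$, then
$$\d(o,ho)=\d_A(o,ho)\le Cn.$$
By properness there are finitely many such $h$. Thus $\{H_1,\dots,H_k\}\h(G,X)$.
\end{proof}

\section{Loxodromic elements}

The next lemma is a combination of known results.

\begin{lem}\label{sim}
Suppose that $g_1,\dots,g_k\in G$ are loxodromic WPD elements for one action on a hyperbolic space. Then they are all loxodromic for some acylindrical action of $G$ on a hyperbolic Cayley graph.
\end{lem}

\begin{proof}
If non-zero powers of two elements are conjugate, then these elements are loxodromic for the same actions. So we may assume that this does not happen for $g_i,g_j$ with $i\ne j$. By \cite[Theorem 6.8]{DGO}, the maximal virtually cyclic subgroups $E_i$ containing $g_i$ form a hyperbolically embedded collection. By \cite[Theorem 5.4]{Osi}, there is $X$ such that $\{E_1,\dots,E_k\}\h(G,X)$ and $G$ acts acylindrically on $\Gamma(G,X\sqcup E_1\sqcup\dots\sqcup E_k)$.

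In this situation \cite[Theorem 5.20]{ABO} states the following: if $Y_i$ generates $E_i$ and $\Gamma(E_i,Y_i)$ is hyperbolic with an acylindrical $E_i$-action, then for $Z=X\cup Y_1\cup\dots\cup Y_k$ the graph $\Gamma(G,Z)$ is hyperbolic with an acylindrical $G$-action. We apply it to finite generating sets $Y_i$. As $Z\setminus X$ is finite, $\{E_1,\dots,E_k\}\h(G,Z)$ by \cite[Corollary 4.27]{DGO}. Paths labelled by words in $Z$ are admissible, so $\langle g_i\rangle$ is unbounded in $\Gamma(G,Z)$. For an acylindrical action this means that $g_i$ is loxodromic \cite[Theorem 1.1]{Osi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lox}]
Generalized loxodromic elements are Morse by Lemma \ref{wpd} (b). Conversely, let $g_1,\dots,g_k$ be Morse elements, let $G$ act on $S$ as in Definition \ref{bic}, and fix $o\in S$. The geodesics $[o,g_i^no]$, where $1\le i\le k$ and $n\ge1$, have a common Morse gauge. By Lemma \ref{morse} we can rescale $S$ so that all of them are $N$-narrow. Let $\Delta$ be the graph from Proposition \ref{graph}. Applying (\ref{dist}) with $A=[o,g_i^no]$, we obtain
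$$\dD(o,g_i^no)\ge\frac{\d(o,g_i^no)}{K+2D}.$$
The right-hand side grows linearly in $n$. Hence every $g_i$ is loxodromic on $\Delta$, and it is WPD by Proposition \ref{graph}. Lemma \ref{sim} completes the proof.
\end{proof}

\section{Some applications}

\begin{proof}[Proof of Corollary \ref{qi}]
Let $G$ be consistently bicombable and quasi-isometric to a finitely generated acylindrically hyperbolic group $H$. By Lemmas \ref{wpd} (b) and \ref{DMS}, the asymptotic cones of $H$ have cut points, and hence so do those of $G$. Being virtually cyclic is a quasi-isometry invariant, so $G$ is not virtually cyclic. Theorem \ref{main} shows that $G$ is acylindrically hyperbolic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{alt}]
If the divergence is not linear, the group is acylindrically hyperbolic by Lemma \ref{biaut} and Theorem \ref{main}. Every acylindrically hyperbolic group has the three listed properties \cite{BF,DGO}; see \cite[Section 8]{Osi}.
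\end{proof}

\begin{proof}[Proof of Corollary \ref{int}]
Let $H_1$ and $H_2$ each be hyperbolically embedded in $G$. By Lemma \ref{nec} they are almost malnormal and Morse. Put $H=H_1\cap H_2$. If $g\notin H$, then $g\notin H_i$ for some $i$, and so $gHg^{-1}\cap H\le gH_ig^{-1}\cap H_i$ is finite. Thus $H$ is almost malnormal. The argument in the proof of Lemma \ref{maln} shows that the intersection of the $r$-neighborhoods of $H_1$ and $H_2$ is covered by finitely many cosets $Hg$. It therefore lies in a bounded neighborhood of $H$, and it follows that $H$ is Morse. Now apply Theorem \ref{he}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABO} C. Abbott, S. Balasubramanya, D. Osin, Hyperbolic structures on groups, \emph{Algebr. Geom. Topol.} \textbf{19} (2019).

\bibitem{ABD} C. Abbott, J. Behrstock, M. Durham, Largest acylindrical actions and stability in hierarchically hyperbolic groups, \emph{Trans. Amer. Math. Soc. Ser. B} \textbf{8} (2021).

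\bibitem{AZ} C. Abbott, S. Zbinden, Connections between the topology of the Morse boundary, the Morse local-to-global property and acylindrical hyperbolicity, arXiv:2605.11126.

\bibitem{Bas} G. Basso, Extending and improving conical bicombings, \emph{Enseign. Math.} \textbf{70} (2024).

\bibitem{BF} M. Bestvina, K. Fujiwara, Bounded cohomology of subgroups of mapping class groups, \emph{Geom. Topol.} \textbf{6} (2002).

\bibitem{Bow} B. Bowditch, Uniform hyperbolicity of the curve graphs, \emph{Pacific J. Math.} \textbf{269} (2014).

\bibitem{CCMT} P.-E. Caprace, Y. Cornulier, N. Monod, R. Tessera, Amenable hyperbolic groups, \emph{J. Eur. Math. Soc.} \textbf{17} (2015).

\bibitem{Cas} C. Cashen, Morse subsets of CAT(0) spaces are strongly contracting, \emph{Geom. Dedicata} \textbf{204} (2020).

\bibitem{CS} R. Charney, H. Sultan, Contracting boundaries of CAT(0) spaces, \emph{J. Topol.} \textbf{8} (2015).

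\bibitem{DGO} F. Dahmani, V. Guirardel, D. Osin, Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces, \emph{Mem. Amer. Math. Soc.} \textbf{245} (2017).

\bibitem{DL} D. Descombes, U. Lang, Convex geodesic bicombings and hyperbolicity, \emph{Geom. Dedicata} \textbf{177} (2015).

\bibitem{DMS} C. Dru\c tu, S. Mozes, M. Sapir, Divergence in lattices in semisimple Lie groups and graphs of groups, \emph{Trans. Amer. Math. Soc.} \textbf{362} (2010); corrigendum, \textbf{370} (2018).

\bibitem{DSZ} C. Dru\c tu, D. Spriano, S. Zbinden, Weak Morse properties in spaces with bounded combings, preprint.

\bibitem{DHS} M. Durham, M. Hagen, A. Sisto, Boundaries and automorphisms of hierarchically hyperbolic spaces, \emph{Geom. Topol.} \textbf{21} (2017).

\bibitem{Eps} D. Epstein, J. Cannon, D. Holt, S. Levy, M. Paterson, W. Thurston, \emph{Word processing in groups}, Jones and Bartlett, 1992.

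\bibitem{GHPS} A. Goldsborough, M. Hagen, H. Petyt, A. Sisto, Induced quasi-isometries of hyperbolic spaces, Markov chains, and acylindrical hyperbolicity (with an appendix by J. Russell), \emph{Groups Geom. Dyn.} (2025), doi:10.4171/GGD/873.

\bibitem{HHP} T. Haettel, N. Hoda, H. Petyt, Coarse injectivity, hierarchical hyperbolicity and semihyperbolicity, \emph{Geom. Topol.} \textbf{27} (2023).

\bibitem{JS} T. Januszkiewicz, J. \'Swi\c atkowski, Simplicial nonpositive curvature, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{104} (2006).

\bibitem{KR} C. Kent, R. Ricks, Asymptotic cones and boundaries of CAT(0) spaces, \emph{Indiana Univ. Math. J.} \textbf{70} (2021).

\bibitem{Lang} U. Lang, Injective hulls of certain discrete metric spaces and groups, \emph{J. Topol. Anal.} \textbf{5} (2013).

\bibitem{MO} A. Minasyan, D. Osin, Erratum to the paper ``Acylindrical hyperbolicity of groups acting on trees'', arXiv:1711.09486.

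\bibitem{OOS} A. Olshanskii, D. Osin, M. Sapir, Lacunary hyperbolic groups, \emph{Geom. Topol.} \textbf{13} (2009).

\bibitem{Osi} D. Osin, Acylindrically hyperbolic groups, \emph{Trans. Amer. Math. Soc.} \textbf{368} (2016).

\bibitem{PSZ} H. Petyt, D. Spriano, A. Zalloum, Hyperbolic models for CAT(0) spaces, \emph{Adv. Math.} \textbf{450} (2024).

\bibitem{RST} J. Russell, D. Spriano, H. C. Tran, Convexity in hierarchically hyperbolic spaces, \emph{Algebr. Geom. Topol.} \textbf{23} (2023).

\bibitem{Sis1} A. Sisto, Contracting elements and random walks, \emph{J. Reine Angew. Math.} \textbf{742} (2018).

\bibitem{Sis2} A. Sisto, Quasi-convexity of hyperbolically embedded subgroups, \emph{Math. Z.} \textbf{283} (2016).

\bibitem{SZ} A. Sisto, A. Zalloum, Morse subsets of injective spaces are strongly contracting, preprint.

\bibitem{Zb} S. Zbinden, Hyperbolic spaces that detect all strongly-contracting directions, preprint.

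\end{thebibliography}

\end{document}
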